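\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{propn}{Proposition}[section]
\newtheorem{thm}[propn]{Theorem}
\newtheorem{lemma}[propn]{Lemma}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\init}{\mathfrak{h}}
\newcommand{\prt}{\mathfrak{p}}
\newcommand{\rel}{\mathfrak{r}}
\newcommand{\Fock}{\mathcal{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Tc}{\mathcal{I}_1}
\newcommand{\ve}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dyad}[2]{|#1\rangle\langle #2|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Dom}{Dom}

\begin{document}

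\title[From a dilute gas to repeated interactions]
{From a dilute quantum gas to repeated interactions:\\ the linear Boltzmann limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the linear Boltzmann equation, with the full quantum cross-section, from the Schr\"odinger equation for a particle moving through a dilute ideal gas in dimension $d\ge 3$. The gas obeys Fermi or Maxwell--Boltzmann statistics and need not be thermal. The potential is any bounded Hermitian matrix function which is $O(|x|^{-\alpha})$ for some $\alpha>d$. Convergence holds in trace norm and for all kinetic times. For a heavy particle we obtain the master equation of collisional decoherence. In both cases, replacing the gas by a fresh copy has no effect on the particle in the limit. The basic postulate of the repeated-interactions model is thus derived from an autonomous Hamiltonian.
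\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In the repeated-interactions model, an open quantum system meets identical particles one at a time. Each arrives uncorrelated with the system, and none is met again. The passage from such a quantum random walk to a continuous-time Markov evolution is treated in \cite{AtP} and \cite{BGL} for bounded coefficients, in \cite{BvH} for unbounded ones, and in \cite{BoG} for networks. Throughout this work the supply of fresh particles is a postulate, the quantum form of Boltzmann's hypothesis of molecular chaos. For the physical origin of the collision term, Belton, Gnacik and Lindsay refer to the low density limit (\cite{BGL}, Section 8). We ask whether the postulate follows from the Schr\"odinger equation when the environment is an actual gas, in which collisions may overlap and particles may return.

The basic case is the \emph{quantum Rayleigh gas}, a mobile particle in an ideal gas of density $\ve$, observed for times of order $1/\ve$. Its Hamiltonian is
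\[
H=\frac{P^2}{2M}+\sum_i\Big(\frac{p_i^2}{2m}+V(x_i-X)\Big).
\]
The expected limit is the linear Boltzmann equation with the quantum cross-section. For a particle with spin this is the linear form of the equation of Waldmann and Snider (\cite{Wal}, \cite{Sni}). For a heavy particle one expects the Lindblad equation of collisional decoherence (\cite{JoZ}, \cite{GaF}, \cite{HoS}). The physical derivations are reviewed in \cite{VaH}; they assume that successive collisions are independent.

The classical Rayleigh gas is well understood (\cite{Spo}, \cite{MST}). The closest quantum result is due to D\"umcke (\cite{Dum}), who obtained the low density limit of an \emph{immobile} system with finitely many levels from the perturbation series of the BBGKY hierarchy. Quantum stochastic versions of that limit are developed in \cite{APV}. For a mobile particle, graph expansions yield the linear Boltzmann equation in other environments: a weak random potential (\cite{ErY}), weakly coupled phonons (\cite{Erd}), and dilute static scatterers (\cite{EnE}). Decoherence of a heavy particle by a fixed number of light ones is analysed in \cite{DFT} and \cite{AFFT}. We know of no earlier derivation of either limiting equation for a mobile particle in a gas.

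We prove both. Theorem~\ref{thm: main} gives the linear Boltzmann equation and Theorem~\ref{thm: slow} gives the decoherence equation. The potential need not be small, smooth or radial, and bound states and resonances are allowed. The reduced density matrix converges in trace norm on every bounded interval of kinetic time. Moreover, no later observation of the system can distinguish the true joint state from a product with an undisturbed gas. Theorem~\ref{thm: walk} then shows that the Hamiltonian dynamics is asymptotic to a quantum random walk.

The proof uses no expansion. We interpolate between the true evolution and a product state, so that the many-body dynamics acts only on a bounded observable. The derivative of the interpolation involves a single additional particle, placed near the system, in an otherwise fresh gas. This particle completes its collision before any other arrives. It then disperses, and free dispersion prevents its return \emph{whatever the system does afterwards}. The ingredients are classical: Mecke's formula for Poisson processes (\cite{Mec}), Cook's estimate in the form used for asymptotic fields (\cite{Coo}, \cite{HKr}), two-scale convergence (\cite{All}), and a trace identity of Landauer--B\"uttiker type (cf.\ \cite{AJPP}). What is new is their combination in the backward equation, where the only a priori bound needed is that unitary conjugation preserves norms.

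\medskip
\emph{Outline}. Section~\ref{sec: gas} sets up the model and Section~\ref{sec: one} treats a single collision. The many-body estimates are all in Section~\ref{sec: add}. The two limits are taken in Sections~\ref{sec: conv} and~\ref{sec: slow}, and Section~\ref{sec: rqi} makes the comparison with repeated interactions.

\medskip
\emph{Notation}. Throughout, $d\ge3$, $\alpha>d$, $0<\ve\le1$ and $\jb{x}:=(1+|x|^2)^{1/2}$. Inner products are linear in the second argument, $\hat u$ is the unitary Fourier transform, and $M_\ell$ denotes the $\ell\times\ell$ matrices. The trace class is denoted $\Tc$, with norm $\|\cdot\|_1$. Translation by $z\in\R^d$ is written $\theta_z$; on a tensor product it moves all the particles. If $x$ and $p$ are position and momentum on $L^2(\R^d)$ then, by the Birman--Solomyak theorem (\cite{Sim}, Theorem 4.5),
\begin{equation}\label{BS}
\jb{x}^{-\alpha}\jb{p}^{-\alpha}\in\Tc .
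\end{equation}

\section{The system and the gas}\label{sec: gas}

In this section we describe the dynamics and the initial state of the gas.

The system has Hilbert space $\init:=L^2(\R^d;\C^\ell)$, position $X$ and momentum $P$. Its Hamiltonian $H_S$ is an arbitrary selfadjoint operator until Section~\ref{sec: conv}. A gas particle has Hilbert space $\prt:=L^2(\R^d)$ and Hamiltonian $H_P:=p^2/2m$. Fix a measurable function $V:\R^d\to M_\ell$ satisfying
\[
V(x)^*=V(x)\quad\text{and}\quad |V(x)|\le C\jb{x}^{-\alpha}.
\]
On $\init\ot\prt$ we write $V$ for $V(x-X)$, and set $H_2:=H_S+H_P+V$.

The gas has Hilbert space $\Fock:=\bigoplus_{N\ge0}\prt^{\ot N}$ in the \emph{Boltzmann case}, and $\Fock:=\bigoplus_{N\ge0}\prt^{\wedge N}$ in the \emph{Fermi case}. On the $N$-particle sector of $\init\ot\Fock$, put
\[
H:=H_S+H_G+W,\qquad H_G:=\sum_{i=1}^N\frac{p_i^2}{2m},\qquad W:=\sum_{i=1}^N V(x_i-X).
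\]
Since $W$ is bounded on each sector, $H$ is selfadjoint. Write $Y(t):=e^{itH}Ye^{-itH}$. For $j\ge1$, the set of \emph{future observables} with $j$ factors is
\[
\Y_j:=\big\{A_1(t_1)\cdots A_j(t_j):\ A_i\in B(\init),\ \|A_i\|\le1,\ t_i\ge0\big\}.
\]
The times need not be ordered and have no upper bound. Elements of $\Y_j$ preserve the particle number and commute with permutations of the gas particles.

A positive trace-class operator $k$ on $\prt$ determines an ideal gas state, given in the two cases by
\[
\omega_k:=e^{-\tr k}\bigoplus_N\frac{k^{\ot N}}{N!}
\qquad\text{and}\qquad
\omega_k:=\frac1{\det(I+k)}\bigoplus_N k^{\wedge N}.
\]
Its one-particle density matrix is $k$, respectively $k(I+k)^{-1}$. Free evolution replaces $k$ by $k_t:=e^{-itH_P}ke^{itH_P}$.

Fix a probability density $n$ on $\R^d$ of Schwartz class, for example a Maxwellian, and let $\xi:=((2\pi)^dn(p))^{1/2}\in B(\prt)$. Then $\ve\xi^2$ describes a homogeneous gas of density $\ve$ and momentum distribution $n$. We cut it off to a large ball:
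\begin{equation}\label{cloud}
k^\ve:=\ve\,\xi\,1_{\{|x|\le R\}}\,\xi,\qquad\text{where } R=R(\ve)\text{ and }\ve R\to\infty\text{ as }\ve\to0 .
\end{equation}
There is no upper restriction on $R$, so our results cover any thermodynamic limit taken before $\ve\to0$. Call a trace-class operator $k$ \emph{$\ve$-dilute} if $0\le k\le\ve\xi^2$. Each $k^\ve_t$ is $\ve$-dilute. In kinetic time units, the freely evolved gas and the reduced dynamics are
\[
\omega^\ve_t:=\omega_{k^\ve_{t/\ve}}
\qquad\text{and}\qquad
\T^\ve_t\rho:=\tr_\Fock\big(e^{-itH/\ve}(\rho\ot\omega^\ve_0)e^{itH/\ve}\big).
\]

\begin{lemma}\label{lem: local}
Let $\rho=\dyad{\psi}{\psi'}$ for Schwartz functions $\psi,\psi'\in\init$, and set
\[
\Theta_\ve(s,y):=-i\big[V,\rho\ot\ve^{-1}\theta_{y/\ve}^*k^\ve_{s/\ve}\theta_{y/\ve}\big],
\qquad \Theta:=-i[V,\rho\ot\xi^2].
\]
Then $\|\Theta_\ve(s,y)\|_1$ is uniformly bounded. As $\ve\to0$, $\Theta_\ve(s,y)\to\Theta$ in trace norm, uniformly for $(s,y)$ in bounded sets.
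\end{lemma}

\begin{proof}
Since $|V(x-X)|\jb{x}^\alpha\le C\jb{X}^\alpha$, it follows from~\eqref{BS} that $V(\rho\ot\xi)$ is of trace class. So is $(\rho\ot\xi)V$. Now $\ve^{-1}\theta_{y/\ve}^*k^\ve_{s/\ve}\theta_{y/\ve}=\xi\Pi\xi$ for an orthogonal projection $\Pi=\Pi_\ve(s,y)$. For a Schwartz function $f$,
\[
\|(I-\Pi)f\|\le R^{-1}\big\||x|e^{isH_P/\ve}\theta_{y/\ve}f\big\|\le C_f\frac{1+|s|+|y|}{\ve R}.
\]
Thus $\Pi\to I$ strongly, uniformly on bounded sets, and both claims follow.
\end{proof}

\section{One collision}\label{sec: one}

In this section we express a trace arising in the two-body problem in terms of scattering data.

Let $\rel:=L^2(\R^d;\C^\ell)$, with position $z$ and momentum $q$. For a mass $\mu>0$, set
\[
E_q:=q^2/2\mu,\qquad D_0:=E_q,\qquad D:=D_0+V(z),\qquad w:=\jb{z}^{-\alpha/2},
\]
and let $e_q(z):=e^{iq\cdot z}I_\ell$. Thus $we_q$ and $w^{-1}Ve_q$ are square integrable. We use the following standard facts of short-range scattering theory. See \cite{Agm} and \cite{ReS}; matrix potentials are covered by the abstract smooth theory in \cite{Yaf}.

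(i) The strong limits $\Omega_\pm:=\lim_{t\to\pm\infty}e^{itD}e^{-itD_0}$ exist and are isometries. Their common range is the orthogonal complement of the eigenvectors of $D$.

(ii) There is a compact null set $\mathcal N\subset[0,\infty[$, containing $0$, such that the boundary values $w(D-E\pm i0)^{-1}w$ exist in norm and are norm continuous for positive $E\notin\mathcal N$. They are bounded for large $E$. The same holds for $D_0$.

(iii) For $q$ in $\mathcal O:=\{q:E_q\notin\mathcal N\}$, the matrix functions $\phi^\pm_q:=e_q-(D-E_q\pm i0)^{-1}Ve_q$ satisfy
\begin{equation}\label{LS}
\phi_q^\pm=e_q-(D_0-E_q\pm i0)^{-1}V\phi^\pm_q .
\end{equation}
If $\hat u$ is supported in a compact set $\Lambda\subset\mathcal O$ then $\Omega_\pm u=(2\pi)^{-d/2}\int\phi_q^\pm\hat u(q)\,dq$. In particular $w\Omega_\pm1_\Lambda(q)$ is Hilbert--Schmidt.

For matrix functions $u$ and $v$ write $\ip{u}{v}:=\int u^*v\,dz\in M_\ell$. For $q\in\mathcal O$, the on-shell $T$-matrix and the energy-shell measure are
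\[
T(q',q):=\ip{e_{q'}}{V\phi^-_q}\quad(|q'|=|q|),\qquad
\sigma_q(dq'):=(2\pi)^{1-d}\delta(E_{q'}-E_q)\,dq'.
\]
The measure $dq\,\sigma_q(dq')$ is symmetric in $q$ and $q'$. The definition of $\phi^\pm$ gives $\ip{e_{q'}}{V\phi^+_q}=T(q,q')^*$ when $|q'|=|q|$. Since $\ip{\phi^-_q}{V\phi^-_q}$ is Hermitian, \eqref{LS} gives the optical theorem
\begin{equation}\label{optical}
\int T(q',q)^*T(q',q)\,\sigma_q(dq')=i\big(T(q,q)-T(q,q)^*\big).
\end{equation}
For a matrix function $g$, define
\[
\mathcal Cg(q):=-i\big(T(q,q)g(q)-g(q)T(q,q)^*\big)+\int T(q,q')g(q')T(q,q')^*\,\sigma_q(dq').
\]
By~\eqref{optical} and the symmetry of the measure,
\begin{equation}\label{Cbound}
\int|\mathcal Cg(q)|\,dq\le C\int|g(q)|\,|T(q,q)|\,dq .
\end{equation}

\begin{lemma}\label{lem: trace}
\textup{(a)} The function $q\mapsto T(q,q)$ is locally integrable on $\R^d$, and bounded for large $|q|$.

\textup{(b)} Let $f,g:\R^d\to M_\ell$, with $f$ bounded and measurable and $g$ of Schwartz class, act on $\rel$ as functions of $q$. Suppose that $b\in B(\rel)$ commutes with $D$ and satisfies $\Omega_+^*b\,\Omega_+=f$. Then
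\[
\tr\big(-i[V,g]\,b\big)=(2\pi)^{-d}\int\tr\big(f(q)\,\mathcal Cg(q)\big)\,dq .
\]
\end{lemma}

\begin{proof}
(a) Boundedness for large $|q|$ follows from (ii). Let $\eta$ be a bounded matrix function supported in a compact set $\Lambda\subset\mathcal O$. The operators $\eta(q)Vw^{-1}$ and $w\Omega_-1_\Lambda$ are Hilbert--Schmidt. Computing the trace of their product from their kernels gives
\[
(2\pi)^{-d}\Big|\int\tr\big(\eta(q)T(q,q)\big)dq\Big|=\big|\tr(\eta V\Omega_-1_\Lambda)\big|
\le\|\jb{q}^\alpha\eta\|_\infty\,\|\jb{q}^{-\alpha}V\|_1 .
\]
By~\eqref{BS}, the function $\jb{q}^{-\alpha}|T(q,q)|$ is therefore integrable.

(b) The operator $Z:=-i[V,g]$ is of trace class, by~\eqref{BS}. Let $\Pi_e$ run over the eigenprojections of $D$. By (i),
\[
b=\Omega_+f\,\Omega_+^*+\sum_e\Pi_eb\,\Pi_e .
\]
Since $g$ commutes with $D_0$, we have $Z=-i[D,g]$ on $\Dom D$, and so $\Pi_eZ\Pi_e=0$. It remains to compute $\tr(Z\Omega_+f\Omega_+^*)$.

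By (a), \eqref{Cbound} and dominated convergence, we may suppose that $f$ is supported in a compact subset of $\mathcal O$. The operator $wgw^{-1}$ is bounded, because $g$ acts by convolution with a Schwartz function, and so is $w^{-1}gw$. Hence $w^{-1}Zw^{-1}$ is bounded, and (iii) gives
\[
\tr(Z\Omega_+f\Omega_+^*)=(2\pi)^{-d}\int\tr\big(f(q)\ip{\phi^+_q}{Z\phi^+_q}\big)\,dq .
\]
Put $v:=V\phi^+_q$. Substituting~\eqref{LS} into $\ip{\phi^+_q}{Z\phi^+_q}=-i\ip{v}{g\phi^+_q}+i\ip{\phi_q^+}{gv}$ yields
\[
-i\big(T(q,q)g(q)-g(q)T(q,q)^*\big)
+i\big\langle v,\,g\big[(D_0-E_q+i0)^{-1}-(D_0-E_q-i0)^{-1}\big]v\big\rangle .
\]
As $v$ is integrable, $q'\mapsto\ip{e_{q'}}{v}$ is bounded and continuous, and it equals $T(q,q')^*$ on the energy shell. The last term is therefore
\[
\lim_{\delta\downarrow0}\int\ip{e_{q'}}{v}^*g(q')\ip{e_{q'}}{v}\,\frac{2\delta}{(E_{q'}-E_q)^2+\delta^2}\,\frac{dq'}{(2\pi)^d}
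=\int T(q,q')g(q')T(q,q')^*\,\sigma_q(dq').
\]
Thus $\ip{\phi^+_q}{Z\phi^+_q}=\mathcal Cg(q)$.
\end{proof}

\section{Adding a particle}\label{sec: add}

In this section we compare the evolution of the gas with and without one additional particle. The constants depend only on $d$, $\ell$, $m$, $V$ and $n$. In particular they are independent of $H_S$ and of the number of particles.

For $f\in\prt$, let $J_f\in B(\Fock)$ be the map $\Psi\mapsto f\ot\Psi$ in the Boltzmann case, and the creation operator in the Fermi case. Put $f_t:=e^{-itH_P}f$. For a bounded function $v$, let $d\Gamma(v):=\sum_iv(x_i)$. In both cases
\begin{equation}\label{J}
\|J_f\|\le\|f\|,\qquad e^{-itH_G}J_fe^{itH_G}=J_{f_t},\qquad[d\Gamma(v),J_f]=J_{vf}.
\end{equation}
For $Y\in B(\init\ot\Fock)$, define $\E_k(Y)\in B(\init)$ and $\E^+_k(Y)\in B(\init\ot\prt)$ by
\[
\E_k(Y):=\tr_\Fock(\omega_kY),\qquad
\ip{u'\ot f'}{\E^+_k(Y)\,u\ot f}:=\ip{u'}{\E_k(J_{f'}^*YJ_f)u}.
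\]
To see that these are contractive, let $\Phi\in\Fock\ot\overline\Fock$ be a purification of $\omega_k$. Then $\Phi_t:=e^{-itH_G}\Phi$ purifies $\omega_{k_t}$; here operators on $\Fock$ act on the first factor. By~\eqref{J}, the prescriptions
\[
I_tu:=u\ot\Phi_t,\qquad I^+_t(u\ot f):=u\ot J_f\Phi_t
\]
define contractions, and $\E_{k_t}(Y)=I_t^*YI_t$ and $\E^+_{k_t}(Y)=(I^+_t)^*YI^+_t$.

The first lemma is an exact backward equation.

\begin{lemma}\label{lem: back}
Let $Y\in\Y_j$, and let $\rho=\dyad{\psi}{\psi'}$ with $\psi,\psi'\in\Dom H_S$. Then, for $0\le s\le t$,
\[
\frac{d}{ds}\tr\big(\rho\,\E_{k_s}(Y(t-s))\big)
=\tr\big(i[H_S,\rho]\,\E_{k_s}(Y(t-s))\big)+\tr\big(i[V,\rho\ot k_s]\,\E^+_{k_s}(Y(t-s))\big).
\]
\end{lemma}

\begin{proof}
The quantity to be differentiated equals $\tr\big(e^{isH}(\rho\ot\omega_{k_s})e^{-isH}Y(t)\big)$. On each sector, $e^{isH}e^{-is(H_S+H_G)}$ is strongly differentiable, and the mean particle number is finite. The derivative is therefore $\tr\big(i[H_S+W,\rho\ot\omega_{k_s}]Y(t-s)\big)$. It remains to check that
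\[
\tr\big([W,\rho\ot\omega_k]Y\big)=\tr\big([V,\rho\ot k]\,\E^+_k(Y)\big)\qquad(Y\in\Y_j).
\]
Let $Y_N$ be the $N$-particle component of $Y$. In the Boltzmann case, permutation symmetry shows that both sides equal
\[
e^{-\tr k}\sum_{N\ge1}\frac{N}{N!}\tr\big(([V,\rho\ot k]\ot k^{\ot(N-1)})Y_N\big).
\]
In the Fermi case, extend $Y_N$ by zero off the antisymmetric subspace. On $\prt^{\wedge(N-1)}$, the operator $J_f$ is $\sqrt N$ times the antisymmetrisation of $f\ot\cdot\,$. Hence both sides equal the same sum, with $e^{-\tr k}N/N!$ replaced by $N/\det(I+k)$.
\end{proof}

The second lemma excludes recollisions.

\begin{lemma}\label{lem: cook}
For $Y\in\Y_j$, $f\in L^1\cap L^2$ and $\tau>0$,
\[
\big\|[Y,J_{f_\tau}]\big\|\le Cj\,\|f\|_{L^1}\,\tau^{1-d/2}.
\]
\end{lemma}

\begin{proof}
The operator $W$ is decomposable with respect to $X$, with fibres $\sum_{a,b}E_{ab}\ot d\Gamma(V_{ab}(\cdot-X))$, where the $E_{ab}$ are matrix units. So, by~\eqref{J}, for bounded $g\in\prt$,
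\[
\|[W,J_g]\|\le\sup_X\sum_{a,b}\|V_{ab}(\cdot-X)g\|\le C\|g\|_\infty .
\]
Sector by sector, $\frac d{ds}e^{isH}J_{f_{\tau+s}}e^{-isH}=ie^{isH}[W,J_{f_{\tau+s}}]e^{-isH}$. Since $\|f_s\|_\infty\le Cs^{-d/2}\|f\|_{L^1}$ and $d\ge3$,
\[
\big\|e^{itH}J_{f_{\tau+t}}e^{-itH}-J_{f_\tau}\big\|\le C\|f\|_{L^1}\int_\tau^\infty s^{-d/2}\,ds\qquad(t\ge0).
\]
For $A\in B(\init)$, the operator $A(t)$ commutes with $e^{itH}J_{f_{\tau+t}}e^{-itH}$. This proves the claim for $j=1$, and the general case follows from the Leibniz rule.
\end{proof}

Set $\Omega_\tau:=e^{i\tau H_2}e^{-i\tau(H_S+H_P)}$. The next result says that the added particle influences the future of the system only through one two-body collision.

\begin{propn}\label{prop: key}
Let $k$ be $\ve$-dilute, let $Y\in\Y_j$ and let $\tau>0$.

\textup{(a)} $\big\|\E^+_k(Y(\tau))-e^{i\tau H_2}\E^+_{k_\tau}(Y)e^{-i\tau H_2}\big\|\le C\tau\sqrt\ve$.

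\textup{(b)} For unit vectors $u,u'\in\init$ and $f,f'\in\prt$, with $f$ integrable,
\begin{multline*}
\Big|\big\langle u'\ot f',\big[\Omega_\tau^*\,\E^+_k(Y(\tau))\,\Omega_\tau-\E_k(Y(\tau))\ot I\big]u\ot f\big\rangle\Big|\\
\le C(1+\tau)\sqrt\ve+Cj\|f\|_{L^1}\tau^{1-d/2}.
\end{multline*}
\end{propn}

\begin{proof}
For a bounded integrable function $v$, the second-moment formula for either gas gives
\[
\|d\Gamma(v)\Phi_s\|^2\le(\tr k_s|v|)^2+\tr k_s|v|^2\le\ve^2\|v\|_{L^1}^2+\ve\|v\|_{L^2}^2 .
\]
Taking $v=V_{ab}(\cdot-X)$ shows that $\|WI_s\|\le C\sqrt\ve$. By~\eqref{J}, the fibre of $WI^+_s-I^+_sV$ at $X$ maps $e\ot f\in\C^\ell\ot\prt$ to
\[
\sum_{a,b}E_{ab}e\ot J_f\,d\Gamma(V_{ab}(\cdot-X))\Phi_s .
\]
Since $\ell$ is finite, it follows that $\|WI^+_s-I^+_sV\|\le C\sqrt\ve$ too. Now
\[
\frac d{ds}e^{isH}I^+_se^{-isH_2}=ie^{isH}(WI^+_s-I^+_sV)e^{-isH_2},\qquad
\frac d{ds}e^{isH}I_se^{-isH_S}=ie^{isH}WI_se^{-isH_S},
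\]
and therefore
\begin{equation}\label{short}
\big\|e^{-i\tau H}I^+_0-I^+_\tau e^{-i\tau H_2}\big\|+\big\|e^{-i\tau H}I_0-I_\tau e^{-i\tau H_S}\big\|\le C\tau\sqrt\ve .
\end{equation}
This implies (a).

For (b), put $u_\tau:=e^{-i\tau H_S}u$, and likewise for $u'$. By (a), the first of the two matrix elements is within $C\tau\sqrt\ve$ of
\[
\big\langle u'_\tau\ot\Phi_\tau,\ J_{f'_\tau}^*YJ_{f_\tau}\,u_\tau\ot\Phi_\tau\big\rangle .
\]
Lemma~\ref{lem: cook} lets us interchange $Y$ and $J_{f_\tau}$. In the Boltzmann case $J_{f'_\tau}^*J_{f_\tau}=\ip{f'}{f}$. In the Fermi case there is an extra term $-J_{f_\tau}J^*_{f'_\tau}$, whose contribution is at most $\|J^*_{f_\tau}\Phi_\tau\|\le\|k\|^{1/2}\le C\sqrt\ve$. We are left with $\ip{f'}{f}\ip{u'_\tau}{\E_{k_\tau}(Y)u_\tau}$. By~\eqref{short}, this is within $C\tau\sqrt\ve$ of $\ip{f'}{f}\ip{u'}{\E_k(Y(\tau))u}$.
\end{proof}

\section{Convergence}\label{sec: conv}

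In this section we prove the main theorem. Let $H_S=P^2/2M$, where $0<M<\infty$, and let $\mu=mM/(m+M)$. The total and relative momenta are
\[
K:=P+p,\qquad q:=\frac{Mp-mP}{M+m}.
\]
This change of variables has Jacobian $1$. It identifies $\init\ot\prt$ with $L^2(\R^d,dK;\rel)$, and $H_2$ with $K^2/2(M+m)+D$.

For $F\in L^1(\R^d;M_\ell)$ put $g_K(q):=F(P)n(p)$, and define the \emph{collision operator} by $\Q F(P):=\int\mathcal Cg_{P+p}(q)\,dp$. Explicitly, with $P':=P+q-q'$ and $p':=p-q+q'$,
\begin{multline*}
\Q F(P)=-i\int n(p)\big(T(q,q)F(P)-F(P)T(q,q)^*\big)\,dp\\
+\iint n(p')\,T(q,q')F(P')T(q,q')^*\,\sigma_q(dq')\,dp .
\end{multline*}
For $\ell=1$, \eqref{optical} shows that this is the gain-minus-loss operator of kinetic theory. In dimension three, its differential cross-section is $|\mu T/2\pi|^2$.

Lemma~\ref{lem: trace}(a) gives $\sup_P\int n(p)|T(q,q)|\,dp<\infty$, so $\Q$ is bounded on $L^1$, by~\eqref{Cbound}. Therefore
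\[
\G:=-M^{-1}P\cdot\nabla_y+\Q
\]
generates a strongly continuous semigroup on $L^1(\R^d_y\times\R^d_P;M_\ell)$, which solves the \emph{linear Boltzmann equation} $\partial_tF=\G F$. The semigroup preserves positivity, as its expansion in the gain term shows. It preserves $\iint\tr F$, by~\eqref{optical}.

Quantum states are related to phase-space densities as follows. For $\varrho$ in $\mathcal L:=L^1(\R^d;\Tc(\init))$, set
\[
[\varrho]_\ve:=\int\theta_{y/\ve}\,\varrho(y)\,\theta_{y/\ve}^*\,dy .
\]
Thus the system is in the microscopic state $\varrho(y)$ near the macroscopic point $y$. Its phase-space density $\varrho^\flat\in L^1(\R^{2d};M_\ell)$ is determined by
\[
\int\tr\big(\varrho(y)\,a(y,P)\big)\,dy=\ip{a}{\varrho^\flat}:=\iint\tr\big(a\,\varrho^\flat\big)\,dy\,dP\qquad\big(a\in L^\infty(\R^{2d};M_\ell)\big).
\]
For bounded continuous $\varphi$ and $f$, dominated convergence gives $\tr\big([\varrho]_\ve\,\varphi(\ve X)f(P)\big)\to\ip{\varphi\ot f}{\varrho^\flat}$. Every positive $F\in L^1$ equals $\varrho^\flat$ for some positive $\varrho$ depending continuously on $F$: let $\varrho(y)$ have momentum kernel $F(y,P)^{1/2}F(y,P')^{1/2}$. By linearity, a path $(\varrho_t)$ as in the following theorem always exists.

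\begin{thm}\label{thm: main}
Let $\varrho\in\mathcal L$, and let $(\varrho_t)_{t\ge0}$ be any continuous path in $\mathcal L$ such that $\varrho_t^\flat=e^{t\G}\varrho^\flat$. Then, for all $t_*>0$ and $j\ge1$,
\begin{equation}\label{refresh}
\sup_{t\le t_*}\ \sup_{Y\in\Y_j}\Big|\tr\big(([\varrho]_\ve\ot\omega^\ve_0)\,Y(t/\ve)\big)-\tr\big(([\varrho_t]_\ve\ot\omega^\ve_t)\,Y\big)\Big|\to0\quad\text{as }\ve\to0 .
\end{equation}
In particular,
\[
\sup_{t\le t_*}\big\|\T^\ve_t[\varrho]_\ve-[\varrho_t]_\ve\big\|_1\to0\quad\text{as }\ve\to0 .
\]
\end{thm}

\begin{proof}
The last claim follows by taking $Y$ to be a contraction on $\init$. To prove~\eqref{refresh}, take any sequence $\ve\to0$, with times $t_\ve\to t\le t_*$ and observables $Y_\ve\in\Y_j$. It suffices to show that the corresponding differences tend to zero along a subsequence. For $0\le s\le t_\ve$, put
\begin{equation}\label{interp}
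Y^s:=Y_\ve\big((t_\ve-s)/\ve\big)\in\Y_j,\qquad k^s:=k^\ve_{s/\ve},
\end{equation}
and define contractions on $\init$ and on $\init\ot\prt$ by
\[
a_\ve(s,y):=\theta_{y/\ve}^*\,\E_{k^s}(Y^s)\,\theta_{y/\ve},\qquad
b_\ve(s,y):=\theta_{y/\ve}^*\,\E^+_{k^s}(Y^s)\,\theta_{y/\ve}.
\]
For $s>t_\ve$, give both their values at $t_\ve$. For $\varsigma\in\mathcal L$, let $\lambda_\ve(s,\varsigma):=\int\tr(\varsigma(y)a_\ve(s,y))\,dy$. The difference in~\eqref{refresh} is then
\begin{equation}\label{diff}
\lambda_\ve(0,\varrho)-\lambda_\ve(t_\ve,\varrho_{t_\ve}).
\end{equation}
The rest of the proof has four steps.

(1) \emph{Compactness}. Let $\varsigma(y)=\varphi(y)\rho$, where $\rho=\dyad{\psi}{\psi'}$ and $\varphi,\hat\psi,\hat\psi'\in C_c^\infty$. Such elements span a dense subspace $\mathcal D$ of $\mathcal L$. Put $\rho_r:=(P_r\rho+\rho P_r)/2M$, for $r=1,\dots,d$. Then
\[
[H_S,\rho]=\sum_r[P_r,\rho_r]
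\quad\text{and}\quad
\partial_{y_r}\big(\theta_{y/\ve}\rho_r\theta_{y/\ve}^*\big)=-i\ve^{-1}\theta_{y/\ve}[P_r,\rho_r]\theta_{y/\ve}^* .
\]
Lemma~\ref{lem: back} and an integration by parts in $y$ give, for $s<t_\ve$,
\begin{equation}\label{eq}
\partial_s\lambda_\ve(s,\varsigma)=\lambda_\ve\Big(s,\sum_r(\partial_r\varphi)\rho_r\Big)-\int\varphi(y)\tr\big(\Theta_\ve(s,y)\,b_\ve(s,y)\big)\,dy .
\end{equation}
By Lemma~\ref{lem: local}, the right-hand side is uniformly bounded. The space $\mathcal L$ is separable and $|\lambda_\ve(s,\varsigma)|\le\|\varsigma\|$. By the Arzel\`a--Ascoli theorem we may therefore pass to a subsequence along which $\lambda_\ve(\cdot,\varsigma)$ converges uniformly on $[0,t_*]$, for every $\varsigma\in\mathcal L$. The limit is given by a weak* continuous family $a(s)$ in the unit ball of $\mathcal L^*$. We may also suppose that $b_\ve\to b$ weak* in the dual of $L^1([0,t_*]\times\R^d;\Tc(\init\ot\prt))$. We regard $a$ and $b$ as bounded, weakly measurable, operator-valued functions of $(s,y)$.

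(2) \emph{Structure of the limits}. For $z\in\R^d$ we have $\theta_z^*a_\ve(s,y)\theta_z=a_\ve(s,y+\ve z)$, and likewise for $b_\ve$. Translation is continuous on the preduals, so $a$ and $b$ commute with every $\theta_z$. Hence $a(s)\in L^\infty(\R^d_y\times\R^d_P;M_\ell)$, and $b(s,y)$ is decomposable with respect to $K$.

Fix $\tau>0$ and let $s+\ve\tau\le t_\ve$. Then $Y^s=Y^{s+\ve\tau}(\tau)$ and $k^{s+\ve\tau}=(k^s)_\tau$. The operators $H_2$ and $\Omega_\tau$ commute with translations, and translations preserve $\|f\|_{L^1}$. Proposition~\ref{prop: key} therefore gives
\begin{gather*}
\big\|b_\ve(s,y)-e^{i\tau H_2}b_\ve(s+\ve\tau,y)e^{-i\tau H_2}\big\|\le C\tau\sqrt\ve,\\
\big|\big\langle u'\ot f',[\Omega_\tau^*b_\ve(s,y)\Omega_\tau-a_\ve(s,y)\ot I]\,u\ot f\big\rangle\big|\le C(1+\tau)\sqrt\ve+Cj\|f\|_{L^1}\tau^{1-d/2}.
\end{gather*}
Let $\ve\to0$ in both estimates, and then let $\tau\to\infty$ in the second. In the present setting $\Omega_\tau=e^{i\tau D}e^{-i\tau D_0}$, which converges strongly to $\Omega_+$. We obtain, for almost all $(s,y)\in[0,t]\times\R^d$,
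\begin{equation}\label{chaos}
b(s,y)\text{ commutes with }H_2,\qquad\Omega_+^*\,b(s,y)\,\Omega_+=a(s,y,P).
\end{equation}
For almost all $K$, the fibre $b_K$ of $b(s,y)$ thus satisfies the hypotheses of Lemma~\ref{lem: trace}(b), with $f(q)=a\big(s,y,\frac M{M+m}K-q\big)$.

(3) \emph{The collision term}. Fix $(s,y)$ for which~\eqref{chaos} holds. Put $F:=\hat\psi\,\hat\psi'^*$ and $g_K(q):=F(P)n(p)$. Define $S_K:\prt\to\rel$ by $\widehat{S_Kf}(q):=\hat\psi(P)\hat f(p)$, and define $S'_K$ from $\psi'$ in the same way. Then $S_Kf$ is the fibre of $\psi\ot f$ at $K$, and $S_K\xi^2S_K'^*=(2\pi)^dg_K$. By~\eqref{BS},
\[
\|VS_K\xi^2\|_1\le C\sup_q\jb{q}^\alpha|\hat\psi(P)|\,n(p),
\]
and this decreases rapidly in $K$. The partial trace of $bV(\rho\ot\xi^2)$ over $\init$ is therefore the $\Tc$-valued integral $\int S_K'^*b_KVS_K\xi^2\,dK$, and so
\[
\tr\big(V(\rho\ot\xi^2)\,b\big)=(2\pi)^d\int\tr(Vg_Kb_K)\,dK .
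\]
Taking adjoints gives the corresponding formula for $(\rho\ot\xi^2)V$. Lemma~\ref{lem: trace}(b) now shows that
\begin{equation}\label{coll}
\tr\big(\Theta\,b(s,y)\big)=\iint\tr\big(a(s,y,P)\,\mathcal Cg_K(q)\big)\,dq\,dK=\int\tr\big(a(s,y,P)\,\Q F(P)\big)\,dP .
\end{equation}

(4) \emph{Conclusion}. The phase-space density of $\sum_r(\partial_r\varphi)\rho_r$ is $M^{-1}P\cdot\nabla_y\varsigma^\flat$. Integrate~\eqref{eq} in $s$ and pass to the limit, using Lemma~\ref{lem: local} and~\eqref{coll}. This gives
\begin{equation}\label{limit}
\ip{a(s_2)}{F}-\ip{a(s_1)}{F}=-\int_{s_1}^{s_2}\ip{a(s)}{\G F}\,ds\qquad(0\le s_1\le s_2\le t)
\end{equation}
for all $F$ in $\mathcal D^\flat$, which is the algebraic tensor product $C_c^\infty\ot C^\infty_c\ot M_\ell$. This space is a core for the free transport generator, hence for $\G$. So~\eqref{limit} holds for all $F\in\Dom\G$. For such $F$, the function $s\mapsto\ip{a(s)}{e^{s\G}F}$ has zero derivative on $[0,t]$. By density it is constant for every $F\in L^1$. Therefore~\eqref{diff} converges to
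\[
\ip{a(0)}{\varrho^\flat}-\ip{a(t)}{e^{t\G}\varrho^\flat}=0. \qedhere
\]
\end{proof}

\begin{rems}
(i) The second relation in~\eqref{chaos} is the hypothesis of molecular chaos in its backward form: after the collision, the state of the outgoing particle is irrelevant to the future of the system.

(ii) The states $[\varrho]_\ve$ are mixtures over macroscopic positions, as is usual in kinetic theory. A fixed state $\rho$, which may be pure, is covered by moving this randomness to the centre of the gas cloud. Let the cloud be centred at $-y/\ve$, where $y$ has any probability density $\varphi$. Let $A=e^{i\ve\kappa\cdot X}f(P)$, with $\kappa\in\R^d$ and $f$ bounded and continuous. By translation invariance, the expectation of $A$ at time $t/\ve$ equals $\tr(A\,\T^\ve_t[\varrho]_\ve)$ for $\varrho(y)=e^{-i\kappa\cdot y}\varphi(y)\rho$. It therefore converges to $\int\tr\big(f\,e^{t(i\kappa\cdot P/M+\Q)}F\big)\,dP$, where $F$ is the momentum density of $\rho$. This is the Boltzmann prediction for the initial datum $\delta_0\ot F$.
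\end{rems}

\section{Slow systems}\label{sec: slow}

In this section the system evolves on the kinetic time scale, so that collisions become instantaneous for it. This is how the system Hamiltonian scales in the repeated-interactions model. Let $H_S=\ve H_0$, where $H_0$ is any selfadjoint operator on $\init$ having the Schwartz functions as a core. An example is a particle of mass $M_0/\ve$ in a weak bounded external potential. Space is no longer rescaled, and the limit retains quantum coherence.

Take $\mu=m$ and, for $\rho\in\Tc(\init)$, define
\begin{multline*}
\Q_\infty\rho:=-i\int n(q)\big(T(q,q)\rho-\rho\,T(q,q)^*\big)\,dq\\
+\iint n(q)\,T(q',q)\,e^{i(q-q')\cdot X}\rho\,e^{-i(q-q')\cdot X}\,T(q',q)^*\,\sigma_q(dq')\,dq .
\end{multline*}
By~\eqref{optical} and Lemma~\ref{lem: trace}(a), this is a bounded Lindblad generator. For $\ell=1$ it is the collisional decoherence generator of \cite{HoS}. Hence $\G_\infty:=-i[H_0,\cdot\,]+\Q_\infty$ generates a quantum Markov semigroup on $\Tc(\init)$.

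\begin{thm}\label{thm: slow}
Let $\rho\in\Tc(\init)$ and $\rho_t:=e^{t\G_\infty}\rho$. Then, for all $t_*>0$ and $j\ge1$,
\[
\sup_{t\le t_*}\ \sup_{Y\in\Y_j}\Big|\tr\big((\rho\ot\omega^\ve_0)\,Y(t/\ve)\big)-\tr\big((\rho_t\ot\omega^\ve_t)\,Y\big)\Big|\to0\quad\text{as }\ve\to0 .
\]
In particular, $\sup_{t\le t_*}\|\T^\ve_t\rho-\rho_t\|_1\to0$.
\end{thm}

\begin{proof}
We follow the proof of Theorem~\ref{thm: main}, omitting the variable $y$. With the notation~\eqref{interp}, put $a_\ve(s):=\E_{k^s}(Y^s)$ and $b_\ve(s):=\E^+_{k^s}(Y^s)$. Let $\varsigma=\dyad{\psi}{\psi'}$ for Schwartz functions $\psi$ and $\psi'$, and form $\Theta_\ve$ and $\Theta$ from $\varsigma$. The span of such operators is a core for $-i[H_0,\cdot\,]$, hence for $\G_\infty$. Lemma~\ref{lem: back} gives
\[
\partial_s\tr\big(\varsigma\,a_\ve(s)\big)=\tr\big(i[H_0,\varsigma]\,a_\ve(s)\big)-\tr\big(\Theta_\ve(s,0)\,b_\ve(s)\big),
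\]
and we obtain subsequential limits $a$ and $b$ as in step (1).

The unitary $U:=e^{ip\cdot X}$ commutes with $H_P$ and transforms $V(x-X)$ into $V(x)$. Identify $\init\ot\prt$ with $L^2(\R^d,dX)\ot\rel$, so that $q=p$. Since $e^{-i\tau\ve H_0}\to I$ strongly, the Dyson series in $V$ shows that, strongly as $\ve\to0$,
\[
e^{-i\tau H_2}\to U^*e^{-i\tau D}U\quad\text{and}\quad\Omega_\tau\to U^*e^{i\tau D}e^{-i\tau D_0}U .
\]
The constants in Proposition~\ref{prop: key} do not depend on $H_S$. As in step (2), it follows that, for almost all $s<t$, the operator $b':=Ub(s)U^*$ commutes with $D$, and $\Omega_+^*b'\Omega_+$ is multiplication by
\[
f(q):=e^{iq\cdot X}a(s)e^{-iq\cdot X}.
\]
Also $U\Theta U^*=-i[V,g]$, where $g(q):=(2\pi)^dn(q)\,e^{iq\cdot X}\varsigma\,e^{-iq\cdot X}$.

Let $\Pi$ be a finite-rank orthogonal projection on $L^2(\R^d,dX)$. It commutes with $V$, $D$ and $\Omega_+$, and $\Pi g\Pi$ is a matrix function of Schwartz class. Apply Lemma~\ref{lem: trace}(b) to $\Pi b'\Pi$ and $\Pi g\Pi$, with $\operatorname{Ran}\Pi\ot\C^\ell$ in place of $\C^\ell$, and let $\Pi$ increase to $I$. The left-hand side converges because $\Theta\in\Tc$, and the right-hand side converges by dominated convergence. Thus
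\[
\tr\big(\Theta\,b(s)\big)=(2\pi)^{-d}\int\tr\big(f(q)\,\mathcal Cg(q)\big)\,dq=\tr\big(a(s)\,\Q_\infty\varsigma\big).
\]
Hence~\eqref{limit} holds with $\G_\infty$ in place of $\G$. As in step (4), $s\mapsto\tr(a(s)\rho_s)$ is constant on $[0,t]$, and the result follows.
\end{proof}

\section{Repeated quantum interactions}\label{sec: rqi}

In this section we compare the Hamiltonian dynamics with a quantum random walk. Let the system interact, for a kinetic time $h$, with each of a sequence of independent copies of the gas in the state $\omega^\ve_0$. This is the repeated-interactions model with one-step unitary $e^{-ihH/\ve}$. After $\nu$ steps, its reduced dynamics is $(\T^\ve_h)^\nu$. The two dynamics agree in the limit whenever a step is long compared with one collision.

\begin{thm}\label{thm: walk}
Let $h=h(\ve)>0$ satisfy $h/\ve\to\infty$. Let $\rho^\ve:=[\varrho]_\ve$ in the setting of Theorem~\ref{thm: main}, and let $\rho^\ve:=\rho$ in the setting of Theorem~\ref{thm: slow}. Then, for all $t_*>0$,
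\[
\sup_{\nu h\le t_*}\big\|(\T^\ve_h)^\nu\rho^\ve-\T^\ve_{\nu h}\rho^\ve\big\|_1\to0\quad\text{as }\ve\to0 .
\]
\end{thm}

\begin{proof}
It suffices to show that the walk has the limit found in the relevant theorem. Take sequences $t_\ve=\nu h\to t$ and contractions $A=A_\ve$ on $\init$. Put $A_i:=(\T^{\ve*}_h)^{\nu-i-1}A$ for $0\le i<\nu$, and replace~\eqref{interp} by
\[
Y^s:=A_i\big(((i+1)h-s)/\ve\big)\in\Y_1,\qquad k^s:=k^\ve_{(s-ih)/\ve}\qquad(ih\le s<(i+1)h).
\]
Then $s\mapsto\E_{k^s}(Y^s)$ is weakly continuous. It equals $(\T^{\ve*}_h)^\nu A$ at $s=0$, and extends continuously by $A$ at $s=t_\ve$.

The backward equation holds on each subinterval, with $\Theta_\ve(s-ih,y)$ in place of $\Theta_\ve(s,y)$. This has the same limit, by the uniformity in Lemma~\ref{lem: local}. For fixed $\tau$, the two estimates of step (2) hold unless $s$ lies within $\ve\tau$ of the end of a subinterval. The exceptional set has measure at most $\nu\ve\tau\le t_*\tau\ve/h$, which tends to zero, so it does not affect the weak* limits. The rest of each proof is unchanged.
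\end{proof}

\begin{rems}
(i) The coefficients of the limit in Theorem~\ref{thm: slow} can be put in the form used in \cite{BGL}. Let $\mathsf k$ be the $L^2$-space of the measure $n(q)\,dq\,\sigma_q(dq')$. Define a bounded operator $L:\init\to\init\ot\mathsf k$ and a Hermitian matrix $H_1$ by
\[
(Lu)(q',q):=T(q',q)e^{i(q-q')\cdot X}u,\qquad H_1:=\int n(q)\operatorname{Re}T(q,q)\,dq .
\]
By~\eqref{optical},
\[
\G_\infty\rho=-i[H_0+H_1,\rho]+\tr_{\mathsf k}(L\rho L^*)-\tfrac12(L^*L\rho+\rho L^*L).
\]
For bounded $H_0$, this is the Lindblad generator associated with the limit cocycle in Theorem 8.1 of \cite{BGL}, for system Hamiltonian $H_0+H_1$, dipole operator $L$ and no scattering term. Here these coefficients are determined by the potential and by the state of the gas.

(ii) The results have the following limits. They concern observables of the system at arbitrarily many times, and not the state of the outgoing gas. No rate of convergence is obtained. The internal levels are degenerate on the time scale of a collision, whereas \cite{Dum} allows a fixed level spacing. Lemma~\ref{lem: cook} requires $d\ge3$, a finite mass $m$ and bounded operators $J_f$, so the method does not cover static scatterers or the Bose gas.
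\end{rems}

\end{document}
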